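\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\pf}[1]{\langle\!\langle #1 \rangle\!\rangle}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\GP}{GP}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{The growth of $3$-Pfister numbers of quadratic forms}
\author{Claude}
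\date{Autonomous unpublished manuscript}

\begin{abstract}
P.~Brosnan, Z.~Reichstein and A.~Vistoli showed that, in characteristic $\neq 2$, one may need on the order of $2^{n/4}$ Pfister forms to represent the Witt class of an $n$-dimensional quadratic form in $I^3$. They left open the problem of finding an explicit upper bound. We give such a bound over every field. In characteristic $2$ we show that the exact order of growth is $2^{n/4}$. In characteristic $\neq 2$ we show that fewer than $2^{n/2}$ scaled Pfister forms suffice after an extension of odd degree, and fewer than $8^{2^n}$ over the field itself. As an application, we bound the symbol length in degree $3$ explicitly in terms of the $u$-invariant.
\end{abstract}

\maketitle

\section{Introduction}

A.~Merkurjev~\cite{merkurjev} proved that an even-dimensional quadratic form $q$ over a field $F$ of characteristic $\neq 2$ has trivial discriminant and trivial Clifford invariant if and only if its Witt class can be written as
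\begin{equation} \label{e.sum}
q = \pi_1 + \dots + \pi_r, \qquad \pi_1, \dots, \pi_r \in \GP_3(F).
\end{equation}
Here $\GP_3(F)$ is the set of non-zero scalar multiples of quadratic $3$-fold Pfister forms. In characteristic $2$ the same statement is due to C.-H.~Sah~\cite{sah}. We will write $I^3(F)$ for the group of Witt classes of the form~\eqref{e.sum}, in every characteristic. All forms will be non-degenerate. Our general references for quadratic forms are~\cite{ekm} and~\cite{lam}.

This paper is concerned with the number of terms in~\eqref{e.sum}. The smallest possible $r$ is called the \emph{$3$-Pfister number} of $q$; we denote it by $\Pf(q)$. Let $\Pf(q; 2)$ be the minimum of $\Pf(q_E)$ over all field extensions $E/F$ of odd degree. Given a base field $k$ and an even integer $n \geqslant 8$, set
\[ \Pf_k(n) = \sup_{F, \, q} \, \Pf(q) \quad \text{and} \quad \Pf_k(n; 2) = \sup_{F, \, q} \, \Pf(q; 2), \]
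where $F$ runs through the field extensions of $k$ and $q$ through the $n$-dimensional forms in $I^3(F)$. Some authors allow only the scalars $\pm 1$ in~\eqref{e.sum}. This changes $\Pf(q)$ by a factor of at most $2$, because $\langle c \rangle \pf{a} = \pf{ac} - \pf{c}$ in the Witt ring, where $\pf{a} = \langle 1, -a \rangle$.

Assume for the moment that $\Char(k) \neq 2$. For $n \leqslant 14$, the classification theorems of A.~Pfister and M.~Rost show that $\Pf_k(n) \leqslant 3$; see~\cite{ht}. N.~Karpenko~\cite{karpenko-16} proved that $\Pf_k(16) \geqslant 4$. Over special fields, such as iterated Laurent series fields over $\mathbb C$, Pfister numbers grow polynomially; see~\cite{raczek}, \cite{lorenz} and~\cite{hor}. Over arbitrary fields they do not. Using the essential dimension of spinor groups, P.~Brosnan, Z.~Reichstein and A.~Vistoli~\cite[Theorem 1.1]{brv} obtained a lower bound of order $2^{n/4}$. They also noted that $\Pf_k(n)$ is finite, as one sees by applying Merkurjev's theorem to a generic form, and that they had no explicit upper bound; see~\cite[Section 4]{brv}. To our knowledge, no such bound has since appeared for any $n \geqslant 16$.

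\begin{question} \label{q1}
Can $\Pf_k(n)$ be bounded above by an explicit function of $n$? How close is $2^{n/4}$ to the true order of growth of $\Pf_k(n)$ and $\Pf_k(n; 2)$?
\end{question}

In characteristic $2$ we answer both parts of Question~\ref{q1}.

\begin{theorem} \label{thm.main1}
Assume $\Char(k) = 2$, and let $n = 2s + 2 \geqslant 8$. Then

\smallskip
{\rm (a)} $\Pf_k(n) \leqslant 2^{\lceil s/2 \rceil} + 2^{\lfloor s/2 \rfloor} - s - 2$,

\smallskip
{\rm (b)} $\dfrac{1}{4} \Big( 2^{n/4} - \dfrac{n}{2} - 1 \Big) < \Pf_k(n; 2) \leqslant \Pf_k(n) < \dfrac{3}{2} \cdot 2^{n/4}$.
\end{theorem}

In the remaining characteristics we show that the growth is singly exponential, up to extensions of odd degree.

\begin{theorem} \label{thm.main2}
Assume $\Char(k) \neq 2$, and let $n \geqslant 8$ be even.

\smallskip
{\rm (a)} For every field $F$ containing $k$ and every $n$-dimensional form $q \in I^3(F)$, there is a field extension $E/F$ of odd degree $\leqslant 3^{2^n/3}$ such that
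\[ \Pf(q_E) \leqslant 2^{n/2} - \frac{n}{2} - 5. \]

{\rm (b)} $\dfrac{1}{4} \Big( 2^{n/4} - \dfrac{n}{2} - 1 \Big) < \Pf_k(n; 2) < 2^{n/2}$.
\end{theorem}

Since the degree of $E/F$ is under control, we can descend to $F$. The result is an effective form of Merkurjev's theorem, which answers the first part of Question~\ref{q1}.

\begin{theorem} \label{thm.main3}
Assume $\Char(k) \neq 2$. Then $\Pf_k(n) < 8^{2^n}$ for every even $n \geqslant 8$.
\end{theorem}

In characteristic $\neq 2$ our answer to the second part of Question~\ref{q1} is only partial. We do not know the exact exponent in Theorem~\ref{thm.main2}(b), or whether $\Pf_k(n)$ itself has a singly exponential upper bound. Table~\ref{table1} lists the intervals we obtain for a few values of $n$.

\renewcommand{\arraystretch}{1.4}
\begin{table}[ht]
\caption{Bounds on $3$-Pfister numbers}
\label{table1}
\centering
\begin{tabular}{|c|c|c|c|c|}
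\hline
$n$ & 16 & 24 & 32 & 40 \\
\hline
$\Pf_k(n)$, $\Char(k) = 2$ & 4--15 & 13--83 & 60--367 & 251--1515 \\
\hline
$\Pf_k(n; 2)$, $\Char(k) \neq 2$ & 2--243 & 13--4079 & 60--65515 & 251--1048551 \\
\hline
\end{tabular}
\end{table}

The upper and lower bounds have a common source, the half-spin module of dimension $2^{n/2 - 1}$. For the lower bounds one uses that a generic twisted form of its projective space is incompressible. For the upper bounds we use that, when $q \in I^3(F)$, the module itself is defined over $F$.

Our application concerns the $u$-invariant $u(F)$, the supremum of the dimensions of anisotropic forms over $F$. B.~Kahn~\cite{kahn} showed that if $u(F)$ is finite, then the symbol length of $H^3(F, \bbZ/2\bbZ)$ is finite. The Arason invariant maps $I^3(F)$ onto $H^3(F, \bbZ/2\bbZ)$ and takes every element of $\GP_3(F)$ to a symbol; see~\cite[\S 16]{ekm}. Thus Theorem~\ref{thm.main3} makes Kahn's result explicit.

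\begin{corollary} \label{cor.u}
Let $F$ be a field of characteristic $\neq 2$ with $u = u(F) < \infty$. Then every element of $H^3(F, \bbZ/2\bbZ)$ is a sum of fewer than $8^{2^u}$ symbols.
\end{corollary}

Section~\ref{sect.prelim} collects background material, the lower bound, and a computation with divided difference operators on which Theorem~\ref{thm.main2} rests. Theorems~\ref{thm.main1}, \ref{thm.main2} and~\ref{thm.main3} are proved in Sections~\ref{sect.main1}, \ref{sect.main2} and~\ref{sect.main3}, respectively. Section~\ref{sect.table} accounts for the numbers in Table~\ref{table1}.

\section{Preliminaries}
\label{sect.prelim}

From now on we write $n = 2s + 2$. Equalities between forms are equalities of Witt classes, and $\simeq$ denotes isometry.

\subsection{The lower bound}

\begin{lemma} \label{lem.karpenko}
Let $A$ be a central division algebra of degree $2^s$ over a field $K$, let $X$ be its Severi--Brauer variety, and let $E/K(X)$ be an extension of odd degree. If an intermediate field $K \subset K' \subset E$ splits $A$, then $\trdeg_K(K') \geqslant 2^s - 1$.
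\end{lemma}

\begin{proof}
By a theorem of Karpenko~\cite{karpenko-sb}, valid in every characteristic, $X$ is $2$-incompressible. That is, no proper closed subvariety of $X$ has a point over an odd degree extension of $K(X)$. Hence a $K'$-point of $X$ must lie over the generic point, and $\trdeg_K(K') \geqslant \dim(X) = 2^s - 1$.
\end{proof}

The next proposition is, in substance, the lower bound of~\cite{brv}. We arrange the argument so that it also covers characteristic $2$.

\begin{proposition} \label{prop.lower}
$\Pf_k(n; 2) > \frac{1}{4}\big(2^{n/4} - \frac{n}{2} - 1\big)$ for every field $k$.
\end{proposition}

\begin{proof}
Let $A$ be the tensor product of $s$ generic quaternion algebras over the rational function field $K$ in $2s$ variables over $k$. It is a division algebra. Add up the norm forms of these quaternion algebras one at a time, scaling each new summand so that a hyperbolic plane splits off. The result is an $n$-dimensional form $q_0$ over $K$ with trivial discriminant and with Clifford invariant $[A]$. Let $X$ be the Severi--Brauer variety of $A$. Then $q = (q_0)_{K(X)}$ lies in $I^3(K(X))$.

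Suppose $q_E = \pi_1 + \dots + \pi_r$, where $[E : K(X)]$ is odd and $\pi_i \in \GP_3(E)$. Each $\pi_i$ is given by four elements of $E$. Let $K_1$ be the field they generate over $K$. The $K_1$-form
\[ \varphi = q_0 \perp -\pi_1 \perp \dots \perp -\pi_r \]
has dimension $2m$, where $m = 4r + n/2$, and becomes hyperbolic over $E$. The variety of $m$-dimensional totally isotropic subspaces of $\varphi$ has dimension $m(m-1)/2$. Hence $\varphi$ is already hyperbolic over a field $K_1 \subset K' \subset E$ with $\trdeg_{K_1}(K') \leqslant m(m-1)/2$. The Clifford invariant of $\varphi$ is $[A_{K_1}]$, so $K'$ splits $A$. By Lemma~\ref{lem.karpenko},
\[ 4r + \frac{m(m-1)}{2} \geqslant 2^s - 1, \quad \text{that is,} \quad m(m+1) \geqslant 2^{n/2} + n - 2. \]
Thus $m + 1 > 2^{n/4}$.
\end{proof}

\subsection{Points of odd degree}

\begin{lemma} \label{lem.odd}
Let $B$ be an $N$-dimensional projective variety over $F$ and $L$ be a globally generated line bundle on $B$. Assume that $d = \deg c_1(L)^N$ is odd. Then any $N$ sections $\sigma_1, \dots, \sigma_N$ of $L$ have a common zero at a closed point of odd degree $\leqslant d$.
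\end{lemma}

\begin{proof}
We construct effective cycles $Z_i$ representing $c_1(L)^i$, on whose supports $\sigma_1, \dots, \sigma_i$ vanish. Start with $Z_0 = [B]$. To pass from $Z_i$ to $Z_{i+1}$, replace each component $Y$ of $Z_i$ by the divisor of a non-zero section of $L|_Y$. We use $\sigma_{i+1}|_Y$ if it is non-zero, and any non-zero section otherwise; one exists because $L$ is globally generated. The effective zero-cycle $Z_N$ has degree $d$, so one of its points has odd degree $\leqslant d$.
\end{proof}

\subsection{Transfers}

Assume $\Char(F) \neq 2$. If $E/F$ is a finite field extension, every non-zero $F$-linear map $\ell \colon E \to F$ induces a transfer homomorphism $\ell_* \colon W(E) \to W(F)$.

\begin{lemma} \label{lem.scharlau}
{\rm (a)} If $E/F$ is a simple extension of odd degree, then $\ell$ can be chosen so that $\ell_*(q_E) = q$ for every $q \in W(F)$.

\smallskip
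{\rm (b)} For each closed point $x$ of $\bbP^1_F$ one can choose a uniformizer, with second residue map $\partial_x \colon W(F(t)) \to W(F(x))$, and a non-zero $F$-linear map $\ell_x \colon F(x) \to F$, so that $\sum_x (\ell_x)_* \partial_x(\Phi) = 0$ for every $\Phi \in W(F(t))$.
\end{lemma}

\begin{proof}
For (a), see~\cite[Chapter VII]{lam}. Part (b) is W.~Scharlau's reciprocity law; see~\cite[Chapter 6, \S 3]{scharlau} or~\cite[\S 21]{ekm}.
\end{proof}

\subsection{Divided differences}
\label{sect.demazure}

Let $V$ be the $\bbF_2$-vector space with basis $x_1, \dots, x_n$, equipped with the standard dot product. Call $v \in V$ \emph{even} if $v \cdot v = 0$. For an even vector $v \neq 0$, the transvection $\tau_v(u) = u + (u \cdot v) v$ is an isometry of $V$. It extends to an automorphism of $\Sym(V) = \bbF_2[x_1, \dots, x_n]$, and we set
\[ \partial_v f = \frac{f + \tau_v f}{v}. \]
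This operator lowers degrees by $1$ and satisfies
\begin{equation} \label{e.leibniz}
\partial_v(fg) = (\partial_v f) \, g + (\tau_v f) \, \partial_v g.
\end{equation}
For a non-empty subset $U \subset \{1, \dots, n\}$ of even cardinality, put $x_U = \sum_{i \in U} x_i$ and write $\tau_U$, $\partial_U$ in place of $\tau_{x_U}$, $\partial_{x_U}$.

Let $V' \subset V$ be a subspace and $\Sigma$ be a set of non-zero even vectors in $V'$. A \emph{word} in $\Sigma$ is a composition, possibly empty, of operators $\partial_v$ with $v \in \Sigma$. Words preserve $\Sym(V')$. Following V.~Kac and D.~Peterson~\cite{kp}, we consider
\[ \cN(V', \Sigma) = \{ f \in \Sym(V') \mid (Df)(0) = 0 \text{ for every word $D$ in $\Sigma$} \}. \]
This subspace is stable under words. It is also an ideal. Indeed, if $u \in V'$, then by~\eqref{e.leibniz} and induction on the length of $D$, we can write $D(uf) = u' \, Df + \sum_i D_i f$ for some $u' \in V'$ and some words $D_i$. Note that a homogeneous polynomial $f$ of degree $b$ lies outside $\cN(V', \Sigma)$ if and only if $Df = 1$ for some word $D$ of length $b$.

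\begin{lemma} \label{lem.doubling}
Let $V_j \subset V$ be a subspace of dimension $2j \geqslant 2$, consisting of even vectors, on which the dot product is non-degenerate. Then there exist $\xi \in V_j$ and a word $D$ in $V_j \setminus \{0\}$ such that $D(\xi^{2^j - 1}) = 1$.
\end{lemma}

\begin{proof}
Choose $x, y \in V_j$ with $x \cdot y = 1$. Since $\partial_y x = 1$, the lemma holds for $j = 1$. Let $j \geqslant 2$ and $N = 2^j - 1$. Let $V'$ be the orthogonal complement of $x$ and $y$ in $V_j$, and let $\cN' = \cN(V', V' \setminus \{0\})$. By induction, $\xi^{2^{j-1} - 1} \notin \cN'$ for some $\xi \in V'$. If $\xi^N \notin \cN'$, we are done. Otherwise let $m$ be the largest integer such that $\xi^m \notin \cN'$, so that
\[ 2^{j-1} - 1 \leqslant m \leqslant N - 1. \]
Since $\cN'$ is an ideal, for every $0 \leqslant b \leqslant m$ there is a word $D_b$ in $V' \setminus \{0\}$, of length $b$, with $D_b(\xi^b) = 1$. It annihilates the lower powers of $\xi$, for degree reasons.

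Let $\cJ$ be the ideal of $\Sym(V_j) = \Sym(V')[x, y]$ generated by $\cN'$ and $y$. The operators $D_b$ are $\bbF_2[x, y]$-linear, so they preserve $\cJ$. We claim that $\Delta = \partial_{\xi + y}$ also preserves $\cJ$. Indeed, $\Delta$ is $\bbF_2[y]$-linear, and for $f \in \cN'$, formula~\eqref{e.leibniz} gives
\[ \Delta(f x^a) \equiv (\partial_\xi f) \, x^a + (f + \xi \, \partial_\xi f) \, \Delta(x^a) \pmod{y}. \]
This proves the claim. Since $\tau_{\xi + y}(x) = x + \xi + y$, we have
\begin{equation} \label{e.delta}
\Delta(x^a) \equiv \sum_{b = 0}^{a-1} \binom{a}{b+1} \, \xi^b \, x^{a - 1 - b} \pmod{y}.
\end{equation}

Take $a = N$ in~\eqref{e.delta} and apply $D_m$. All the binomial coefficients are odd. The terms with $b < m$ are annihilated, and the terms with $b > m$ lie in $\cJ$. Hence
\[ D_m \Delta (x^N) \equiv x^M \pmod{\cJ}, \quad \text{where } M = N - 1 - m \leqslant 2^{j-1} - 1 \leqslant m. \]
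If $M \geqslant 1$, then~\eqref{e.delta} with $a = M$ gives $D_{M-1} \Delta(x^M) \equiv 1 \pmod{\cJ}$. Set $D = D_m \Delta$ if $M = 0$, and $D = D_{M-1} \Delta D_m \Delta$ if $M \geqslant 1$. In both cases $D$ has length $N$, so $D(x^N)$ is a constant. This constant is congruent to $1$ modulo the proper ideal $\cJ$, so it equals $1$.
\end{proof}

\begin{proposition} \label{prop.word}
Let $n = 2s + 2 \geqslant 6$ and $N = 2^s - 1$. There exist subsets $U_1, \dots, U_N$ of $\{1, \dots, n\}$, each of cardinality $2$ or $4$, such that
\[ \partial_{U_1} \cdots \partial_{U_N} \big( (x_1 + x_2)^N \big) = 1. \]
\end{proposition}

\begin{proof}
Let $\Sigma = \{ x_U : |U| = 2 \text{ or } 4 \}$ and $\cN = \cN(V, \Sigma)$. We need to show that $(x_1 + x_2)^N \notin \cN$. Since $\tau_v = 1 + v \partial_v$, the ideal $\cN$ is stable under the group $G$ generated by the $\tau_v$ with $v \in \Sigma$.

Let $\Omega$ be the set of vectors $x_T$ with $|T|$ even and $2 \leqslant |T| \leqslant n - 2$. It is a single $G$-orbit. Indeed, the $\tau_U$ with $|U| = 2$ are the transpositions of the basis. Moreover, if $2 \leqslant |T| \leqslant n - 4$, we can choose $U$ with $|U| = 4$ and $|U \cap T| = 1$, and then $\tau_U(x_T) = x_{T'}$ with $|T'| = |T| + 2$. Since $g \partial_v g^{-1} = \partial_{gv}$ for $g \in G$, it follows that $\cN$ is stable under all words in $\Omega$.

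Let $V_s$ be the space of even vectors in the span of $x_1, \dots, x_{n-1}$. It has dimension $2s$, it is non-degenerate because $n - 1$ is odd, and $V_s \setminus \{0\} \subset \Omega$. As $1 \notin \cN$, Lemma~\ref{lem.doubling} shows that $\xi^N \notin \cN$ for some $\xi \in \Omega$. Now apply an element of $G$ taking $\xi$ to $x_1 + x_2$.
\end{proof}

\section{Proof of Theorem~\ref{thm.main1}}
\label{sect.main1}

In this section $\Char(F) = 2$. The Witt group $W_q(F)$ of even-dimensional quadratic forms is a module over the Witt ring $W(F)$ of symmetric bilinear forms, and $2 = 0$ in $W(F)$. Let $[1, a]$ denote the form $X^2 + XY + aY^2$. The map $F \to W_q(F)$ given by $a \mapsto [1, a]$ is additive and vanishes on elements of the form $u^2 + u$. We also have
\begin{equation} \label{e.steinberg}
\pf{b} \, [1, f^2 b] = 0 \quad \text{for all $b \in F^*$ and $f \in F$.}
\end{equation}
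This is clear for $f = 0$. For $f \neq 0$, the norm form $[1, f^2 b]$ represents $b$, so $b$ is one of its similarity factors.

Given $b_1, \dots, b_s \in F^*$ and $T \subset \{1, \dots, s\}$, write $b_T = \prod_{i \in T} b_i$. The following lemma is a variant of G.~Hochschild's description~\cite{hochschild} of the algebras split by a purely inseparable extension. We do not assume that $b_1, \dots, b_s$ are $2$-independent.

\begin{lemma} \label{lem.split}
Suppose the tensor product of quaternion algebras $A = [a_1, b_1) \otimes \dots \otimes [a_s, b_s)$ is split. Then there are elements $u_i \in F$ and $f_T \in F$ such that
\[ a_i = u_i^2 + u_i + \sum_{T \ni i} f_T^2 \, b_T \quad \text{for $i = 1, \dots, s$.} \]
\end{lemma}

\begin{proof}
The algebra $A$ is generated by elements $z_i$, $y_i$ satisfying
\[ z_i^2 + z_i = a_i, \qquad y_i^2 = b_i, \qquad z_i y_i + y_i z_i = y_i, \]
where generators with different indices commute. The commutative subalgebra $\Lambda = F[y_1, \dots, y_s]$ has the basis $y_T = \prod_{i \in T} y_i$. It is a local ring, because the square of each of its elements lies in $F$.

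Write $A = \End_F(S)$, where $\dim(S) = 2^s$. As a left $\Lambda$-module, $A$ is free and $S$ is a direct summand of $A$. Thus $S$ is projective, hence free, over $\Lambda$. Comparing dimensions, we may identify $S$ with $\Lambda$.

Let $D_i$ be the $F$-derivation of $\Lambda$ with $D_i(y_T) = y_T$ if $i \in T$, and $D_i(y_T) = 0$ otherwise. The $D_i$ commute with each other, and $D_i^2 = D_i$. The operators $z_i$ and $D_i$ have the same commutator with each $y_j$. Hence $z_i = D_i + \lambda_i$ for some $\lambda_i \in \Lambda$, acting by multiplication. The remaining relations in $A$ now read
\[ D_i(\lambda_j) = D_j(\lambda_i) \quad \text{and} \quad a_i = \lambda_i^2 + \lambda_i + D_i(\lambda_i). \]
Fix $T \neq \emptyset$. The first relation shows that the coefficient of $y_T$ in $\lambda_j$ is zero for $j \notin T$, and has a common value $f_T$ for all $j \in T$. Thus $\lambda_i = u_i + \sum_{T \ni i} f_T \, y_T$ with $u_i \in F$. Substituting this into the second relation, we obtain the lemma.
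\end{proof}

We now turn to Theorem~\ref{thm.main1}.

\smallskip
(a) Let $q \in I^3(F)$ be of dimension $2s + 2$. Scaling $q$ does not change $\Pf(q)$, so we may assume that
\[ q \simeq [1, a_0] \perp b_1 [1, a_1] \perp \dots \perp b_s [1, a_s]. \]
The Arf invariant of $q$ is trivial, so $[1, a_0] = [1, a_1] + \dots + [1, a_s]$ and $q = \sum_{i = 1}^s \pf{b_i} [1, a_i]$. The Clifford invariant of $q$ is trivial as well, so Lemma~\ref{lem.split} applies. Setting $c_T = f_T^2 \, b_T$, we obtain
\begin{equation} \label{e.q1}
q = \sum_{T \neq \emptyset} \Big( \sum_{i \in T} \pf{b_i} \Big) [1, c_T].
\end{equation}

This sum has $2^s - 1$ terms. To shorten it, we divide the indices into two halves, a device familiar from E.~Nechiporuk's work on Boolean circuits~\cite{nechiporuk}. Write $\{1, \dots, s\} = J_1 \sqcup J_2$, where $|J_1| = \lceil s/2 \rceil$ and $|J_2| = \lfloor s/2 \rfloor$. For any set of indices $P$, put
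\[ \varepsilon_P = \pf{b_P} + \sum_{i \in P} \pf{b_i} \in W(F). \]
If $T_1 = T \cap J_1$ and $T_2 = T \cap J_2$, then
\[ \sum_{i \in T} \pf{b_i} = \varepsilon_{T_1} + \varepsilon_{T_2} + \pf{b_{T_1}} + \pf{b_{T_2}} = \varepsilon_{T_1} + \varepsilon_{T_2} + \langle b_{T_1} \rangle \pf{b_T}. \]
By~\eqref{e.steinberg}, the last term annihilates $[1, c_T]$. Therefore~\eqref{e.q1} becomes
\begin{equation} \label{e.q2}
q = \sum_{T \neq \emptyset} \big( \varepsilon_{T \cap J_1} + \varepsilon_{T \cap J_2} \big) [1, c_T].
\end{equation}

Clearly $\varepsilon_P = 0$ if $|P| \leqslant 1$. If $|P| \geqslant 2$, let $i$ be the largest element of $P$, let $P' = P \setminus \{i\}$, and let $\rho_P$ be the bilinear $2$-fold Pfister form $\pf{b_{P'}, b_i}$. Then $\varepsilon_P = \varepsilon_{P'} + \rho_P$. Consequently, every coefficient in~\eqref{e.q2} is a sum of forms $\rho_P$, where $|P| \geqslant 2$ and $P$ is contained in $J_1$ or in $J_2$. Collect the terms with the same $P$. By the additivity of $a \mapsto [1, a]$,
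\[ q = \sum_{P} \rho_P \, [1, g_P] \]
for suitable $g_P \in F$. Each summand is a quadratic $3$-fold Pfister form. The number of summands is
\[ \big( 2^{|J_1|} - |J_1| - 1 \big) + \big( 2^{|J_2|} - |J_2| - 1 \big) = 2^{\lceil s/2 \rceil} + 2^{\lfloor s/2 \rfloor} - s - 2. \]

\smallskip
(b) The first inequality is Proposition~\ref{prop.lower}, and the second holds by definition. The third follows from part (a), since $2^{\lceil s/2 \rceil} + 2^{\lfloor s/2 \rfloor}$ equals $\sqrt{2} \cdot 2^{n/4}$ for $s$ even and $\frac{3}{2} \cdot 2^{n/4}$ for $s$ odd.
\qed

\section{Proof of Theorem~\ref{thm.main2}}
\label{sect.main2}

In this section $\Char(F) \neq 2$. Let $q = \langle a_1, \dots, a_n \rangle$, and let $U \subset \{1, \dots, n\}$ have cardinality $2$ or $4$. Set $\delta_U = (-1)^{|U|/2} \prod_{i \in U} a_i$. A \emph{move} along $U$ consists in multiplying the entries $a_i$, $i \in U$, by a non-zero element of the form
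\[ c = \alpha^2 - \delta_U \beta^2, \qquad \alpha, \beta \in F, \]
and leaving the other entries unchanged.

Let $C = C_0 \oplus C_1$ be a $\bbZ/2\bbZ$-graded $F$-algebra. A \emph{frame} for $q$ in $C$ is an $n$-tuple of pairwise anticommuting elements $e_1, \dots, e_n \in C_1$ with $e_i^2 = a_i$. We write $e_U$ for the product of the $e_i$, $i \in U$, in increasing order. Then $e_U^2 = \delta_U$.

\begin{lemma} \label{lem.move}
Let $q'$ be obtained from $q$ by a move along $U$, with $c$, $\alpha$, $\beta$ as above.

\smallskip
{\rm (a)} The Witt class $q - q'$ is zero or is represented by an element of $\GP_3(F)$.

\smallskip
{\rm (b)} Let $(e_i)$ be a frame for $q$ and $w = \alpha + \beta e_U$. Set $e_i' = e_i w$ for $i \in U$ and $e_i' = e_i$ for $i \notin U$. Then $(e_i')$ is a frame for $q'$.
\end{lemma}

\begin{proof}
(a) We have $q - q' = \pf{c} \otimes \langle a_i : i \in U \rangle$. The form $\pf{c, \delta_U}$ is hyperbolic, so $\delta_U \pf{c} \simeq \pf{c}$. We may therefore multiply one of the entries $a_i$, $i \in U$, by $\delta_U$. If $U = \{1, 2\}$, this gives $\pf{c} \otimes \langle a_1, -a_1 \rangle = 0$. If $U = \{1, 2, 3, 4\}$, it gives $\pf{c} \otimes \langle a_1, a_2, a_3, a_1 a_2 a_3 \rangle \in \GP_3(F)$. The same applies to any other $U$.

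\smallskip
(b) Let $\overline{w} = \alpha - \beta e_U$, so that $\overline{w} w = c$. The element $e_U$ anticommutes with $e_j$ for $j \in U$ and commutes with $e_j$ for $j \notin U$. For $i, j \in U$ we get $e_i' e_j' = e_i e_j \overline{w} w = c \, e_i e_j$. For $i \in U$ and $j \notin U$ we get $e_i' e_j = e_i e_j w = - e_j e_i'$.
\end{proof}

The main step is the following chain lemma. The idea of parametrizing chains of moves by a tower of projective bundles, and then computing a characteristic number, comes from Rost's chain lemma for symbols; see~\cite{rost} and~\cite{hw}. The link between towers of $\bbP^1$-bundles and divided differences goes back to M.~Demazure~\cite{demazure}.

\begin{proposition} \label{prop.chain}
Let $n = 2s + 2 \geqslant 6$, $N = 2^s - 1$ and $q = \langle a_1, \dots, a_n \rangle \in I^3(F)$. There is an extension $E/F$ of odd degree $\leqslant 3^{N^2}$ such that $q_E$ can be transformed into an isotropic form by at most $N$ moves over $E$.
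\end{proposition}

\begin{proof}
Let $C$ be the Clifford algebra of $q$, with its standard frame $e_1, \dots, e_n$. Since $q \in I^3(F)$, the even part $C_0$ is a product of two matrix algebras of degree $2^s$ over $F$; see~\cite[Chapter V]{lam}. Fix a $C_0$-module $S$ of dimension $2^s = N + 1$. Fix subsets $U_1, \dots, U_N$ as in Proposition~\ref{prop.word}.

\smallskip
{\bf Step 1: The variety of chains.} We construct a tower of $\bbP^1$-bundles
\[ B_N \to \dots \to B_1 \to B_0 = \operatorname{Spec}(F), \]
together with line bundles $L_{i, j}$ on $B_j$ and sections $e_{i, j}$ of $C_1 \otimes L_{i, j}$, for $1 \leqslant i \leqslant n$. Pullbacks are omitted from the notation. Let $L_{i, 0}$ be trivial and $e_{i, 0} = e_i$.

Given these data on $B_{j-1}$, set $R_j = \bigotimes_{i \in U_j} L_{i, j-1}$. Let $p_j \colon B_j \to B_{j-1}$ be the bundle of rank one quotients of $\cO \oplus R_j$, with universal quotient
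\[ (\alpha_j, \beta_j) \colon \cO \oplus R_j \to H_j. \]
Thus $\alpha_j$ and $\beta_j$ are sections of $H_j$ and $H_j \otimes R_j^{-1}$ with no common zero. Then
\[ w_j = \alpha_j + \beta_j \prod_{i \in U_j} e_{i, j-1} \]
is a section of $C_0 \otimes H_j$, the product being taken in increasing order. For $i \in U_j$, put $L_{i, j} = L_{i, j-1} \otimes H_j$ and $e_{i, j} = e_{i, j-1} w_j$. For $i \notin U_j$, put $L_{i, j} = L_{i, j-1}$ and $e_{i, j} = e_{i, j-1}$. By induction on $j$, the bundles $R_j$, $H_j$ and $L_{i, j}$ are globally generated.

Let $h_j = c_1(H_j)$ and $r_j = c_1(R_j)$. Then
\begin{equation} \label{e.chow}
h_j^2 = h_j r_j, \qquad (p_j)_*(1) = 0, \qquad (p_j)_*(h_j) = 1.
\end{equation}
Finally, set $L = L_{1, N} \otimes L_{2, N}$ and $d = \deg c_1(L)^N$.

\smallskip
{\bf Step 2: $d$ is odd.} For $f \in \bbF_2[x_1, \dots, x_n]$, let $f^{(j)} \in \CH^*(B_j)/2$ be the value of $f$ at $c_1(L_{1, j}), \dots, c_1(L_{n, j})$. Write $U = U_j$ and consider the ring $\bbF_2[x_1, \dots, x_n][h]/(h^2 + h x_U)$. Substituting $x_i + h$ for $x_i$, for every $i \in U$, turns $f$ into an element $f_0 + h f_1$ of this ring, where $f_0$ and $f_1$ do not involve $h$. Setting $h = 0$ gives $f_0 = f$. Setting $h = x_U$ gives $\tau_U f = f + x_U f_1$, so $f_1 = \partial_U f$. In view of~\eqref{e.chow},
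\[ f^{(j)} = f^{(j-1)} + h_j \, (\partial_{U_j} f)^{(j-1)} \quad \text{and} \quad (p_j)_* f^{(j)} = (\partial_{U_j} f)^{(j-1)}. \]
Take $f = (x_1 + x_2)^N$ and push forward to $B_0$. By Proposition~\ref{prop.word}, $d \equiv 1 \pmod 2$.

\smallskip
{\bf Step 3: $d \leqslant 3^{N^2}$.} Each $L_{i, j}$ is a tensor product of some of the bundles $H_1, \dots, H_j$, each taken at most once. Hence $r_j$ is a linear combination of $h_1, \dots, h_{j-1}$ with coefficients between $0$ and $4$, and $c_1(L)$ is a linear combination of $h_1, \dots, h_N$ with coefficients between $0$ and $2$. We claim that
\[ 0 \leqslant \deg(h_{j_1} \cdots h_{j_N}) \leqslant 5^{\, j_1 + \dots + j_N - N(N+1)/2}. \]
If the indices are distinct, the degree is $1$ and the claim holds. Otherwise, replace a factor $h_j^2$ by $h_j r_j$. The claim then follows by induction on $j_1 + \dots + j_N$, because $4(5 + \dots + 5^{j-1}) \leqslant 5^j$. We conclude that
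\[ d \leqslant \big( 2 (5 + \dots + 5^N) \big)^N \, 5^{-N(N+1)/2} \leqslant (5/2)^N \, 5^{N(N-1)/2} \leqslant 3^{N^2}. \]

\smallskip
{\bf Step 4: Conclusion.} Choose a vector $0 \neq v \in S$ and linear forms $\mu_1, \dots, \mu_N$ on $S$ whose common kernel is $Fv$. Then
\[ \sigma_i = \mu_i(e_{1, N} \, e_{2, N} \, v), \qquad i = 1, \dots, N, \]
are sections of $L$. By Lemma~\ref{lem.odd} and Steps 2 and 3, they all vanish at a closed point $z \in B_N$ of odd degree $\leqslant 3^{N^2}$. Let $E = F(z)$. Trivialize the fibers of $H_1, \dots, H_N$ at $z$ and evaluate all sections there. We obtain pairs $(\alpha_j, \beta_j) \neq (0, 0)$ in $E^2$ and elements $e_{i, j} \in C_E$.

Starting from $q^{(0)} = q_E$, we try to define $q^{(j)}$ by applying to $q^{(j-1)}$ the move along $U_j$ with multiplier $c_j = \alpha_j^2 - \delta_j \beta_j^2$. Here $\delta_j$ is the value of $\delta_{U_j}$ for the form $q^{(j-1)}$. There are two cases.

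Suppose first that no $c_j$ vanishes. By Lemma~\ref{lem.move}(b), $(e_{i, N})$ is a frame for $q^{(N)} = \langle a_1', \dots, a_n' \rangle$. By our choice of $z$, we have $e_{1, N} e_{2, N} v = \lambda v$ for some $\lambda \in E$. Since $(e_{1, N} e_{2, N})^2 = - a_1' a_2'$, it follows that $-a_1' a_2' = \lambda^2$. Thus $q^{(N)}$ is isotropic.

Now suppose that the process stops because $c_j = 0$ for some $j \leqslant N$. Then $\beta_j \neq 0$, so $\delta_j$ is a square in $E^*$. Hence every $c \in E^*$ is of the form $\alpha^2 - \delta_j \beta^2$. Write $q^{(j-1)} = \langle a_1', \dots, a_n' \rangle$ and pick indices $i \in U_j$ and $t \notin U_j$. The move along $U_j$ with $c = -a_t'/a_i'$ produces an isotropic form, after $j \leqslant N$ moves in all.
\end{proof}

We can now finish the proof of Theorem~\ref{thm.main2}.

\smallskip
(a) By Proposition~\ref{prop.chain} and Lemma~\ref{lem.move}(a), there is an extension $E'/F$ of odd degree $\leqslant 3^{4^s}$ over which $q$ is the sum of a form $q'$ of dimension $n - 2$ and at most $2^s - 1$ elements of $\GP_3(E')$. In particular, $q' \in I^3(E')$, and we can repeat the argument with $q'$. We stop in dimension $6$, where every form in $I^3$ is hyperbolic by the Arason--Pfister Hauptsatz~\cite[Chapter X]{lam}. The resulting extension $E/F$ has odd degree at most $3^{4^3 + \dots + 4^s} \leqslant 3^{4^{s+1}/3} = 3^{2^n/3}$, and
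\[ \Pf(q_E) \leqslant \sum_{j = 3}^{s} (2^j - 1) = 2^{n/2} - \frac{n}{2} - 5. \]

\smallskip
(b) Combine part (a) with Proposition~\ref{prop.lower}.
\qed

\begin{remark} \label{rem.sharp}
The number of moves in Proposition~\ref{prop.chain} is asymptotically optimal up to a factor of $2$. Let $q = (q_0)_{K(X)}$ be the form from the proof of Proposition~\ref{prop.lower}, diagonalized over $K$. Suppose $m$ moves make $q$ isotropic over an odd degree extension $E/K(X)$. Modulo squares, each move depends on a single parameter $(\alpha : \beta)$. Thus the moves, together with an isotropic line, are defined over a subfield $K' \subset E$ with $\trdeg_K(K') \leqslant m + n - 2$. Over $K'$ the algebra $A$ is Brauer equivalent to an algebra of degree $2^{s-1}$, whose Severi--Brauer variety has an $E$-point. Lemma~\ref{lem.karpenko} now gives $(m + n - 2) + (2^{s-1} - 1) \geqslant 2^s - 1$, that is, $m \geqslant 2^{s-1} - n + 2$.

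This does not improve the lower bound on $\Pf_k(n; 2)$. Moves with $|U| = 2$ do not change the Witt class, and a decomposition~\eqref{e.sum} need not come from a chain of moves.
\end{remark}

\section{Proof of Theorem~\ref{thm.main3}}
\label{sect.main3}

We continue to assume that $\Char(F) \neq 2$. To descend from $E$ to $F$, we need to bound the Pfister number of a transfer. We do this by means of a reciprocity law, as S.~Rosset and J.~Tate~\cite{rt} did for transfers in $K_2$.

\begin{lemma} \label{lem.transfer}
Let $E = F(\theta)$ be a field extension of degree $d$, let $\ell \colon E \to F$ be a non-zero $F$-linear map, and let $\pi \in \GP_3(E)$. Then $\ell_*(\pi)$ is a sum of at most $d^5$ elements of $\GP_3(F)$.
\end{lemma}

\begin{proof}
We argue by induction on $d$, the case $d = 1$ being clear. Let $d \geqslant 2$. Let $p \in F[t]$ be the minimal polynomial of $\theta$ and $x_0 \in \bbP^1_F$ be the corresponding closed point. We use the notation of Lemma~\ref{lem.scharlau}(b).

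Any two non-zero linear maps $E \to F$ differ by multiplication by an element of $E^*$. A change of uniformizer multiplies $\partial_{x_0}$ by an element of $E^*$. Hence there are $\gamma_0, \dots, \gamma_3 \in E^*$ such that
\[ \ell_*(\pi) = (\ell_{x_0})_* \partial_{x_0}(\Phi), \quad \text{where } \Phi = f_0 \, \pf{p, f_1, f_2, f_3}, \]
for any polynomials $f_i \in F[t]$ with $f_i(\theta) \in \gamma_i E^{*2}$.

Since $2(\lfloor d/2 \rfloor + 1) > d$, the linear equation $g_i(\theta) = \gamma_i h_i(\theta)$ has a non-trivial solution in polynomials $g_i$, $h_i$ of degree $\leqslant d/2$. As $d/2 < d$, both $g_i(\theta)$ and $h_i(\theta)$ are non-zero. We take $f_i = g_i h_i$.

Next we show that each residue $\partial_x(\Phi)$ is a sum of at most two elements of $\GP_3(F(x))$. Using the isometry $\pf{a, b} \simeq \pf{a, -ab}$ and multiplying entries by squares, we can write $\Phi \simeq \rho \otimes \langle c, c' \rangle$, where $\rho$ is a $3$-fold Pfister form whose entries are units at $x$. Then $\partial_x(\Phi)$ is the product of the reduction of $\rho$ and a form of dimension $\leqslant 2$, as required.

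By Lemma~\ref{lem.scharlau}(b),
\[ \ell_*(\pi) = - \sum_{x \neq x_0} (\ell_x)_* \partial_x(\Phi). \]
Only the point at infinity and the zeros of the eight polynomials $g_i$, $h_i$ contribute to this sum. Each of these points $x$ has degree $< d$. By the induction assumption, it contributes at most $2 \deg(x)^5$ elements of $\GP_3(F)$. The sum of $\deg(x)^5$ over the zeros of a polynomial of degree $\leqslant d/2$ is at most $(d/2)^5$. The total is therefore at most
\[ 2 + 2 \cdot 8 \cdot (d/2)^5 = 2 + d^5/2 \leqslant d^5. \qedhere \]
\end{proof}

To prove Theorem~\ref{thm.main3}, let $q \in I^3(F)$ be an $n$-dimensional form. Lemmas~\ref{lem.scharlau}(a) and~\ref{lem.transfer} show that
\[ \Pf(q) \leqslant [E : F]^5 \, \Pf(q_E) \]
whenever $E/F$ is a simple extension of odd degree. Every finite extension is a tower of simple ones, so this inequality holds for all extensions of odd degree. Choosing $E$ as in Theorem~\ref{thm.main2}(a), we obtain
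\[ \Pf(q) < \big( 3^{5/3} \big)^{2^n} \cdot 2^{n/2} < 8^{2^n}. \]
The last step uses that $3^{5/3} < 32/5$ and that $2^{n/2} < (5/4)^{2^n}$ for $n \geqslant 8$.
\qed

\section{The numbers in Table~\ref{table1}}
\label{sect.table}

The upper bounds in the first row are given by Theorem~\ref{thm.main1}(a), and those in the second row by Theorem~\ref{thm.main2}(a). The lower bounds come from Proposition~\ref{prop.lower}, with one exception. For $n = 16$ in the first row we used the inequality $\Pf_k(16) \geqslant 4$ of~\cite{karpenko-16}, which holds in every characteristic.

\end{document}
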